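\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ca}{\operatorname{Ca}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\V}{\mathcal{V}}

\begin{document}
\title[The Calabi flow on ruled manifolds]{Long-Time Existence and Convergence of the Calabi Flow on Ruled Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Calabi flow on the projectivization of an arbitrary holomorphic vector bundle $E$ over a compact Riemann surface of positive genus, in K\"ahler classes with small fibers. Starting from the metric determined by any Hermitian metric on $E$ and any metric on the base, we prove that the flow exists for all time, with curvature estimates of every order that are uniform in the class. Modulo diffeomorphisms, it converges to an extremal metric on the projectivization of the Harder--Narasimhan--Seshadri graded bundle of $E$. This confirms Donaldson's conjectural picture for these flows, in all dimensions and without symmetry.
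\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the Calabi flow
\[
\frac{\partial\omega}{\partial t}=\ddb S(\omega)
\]
on a ruled manifold $\pi:X=\PP(E)\to\Sigma$. Here $S=\tr_\omega\operatorname{Ric}(\omega)$, $\Sigma$ is a compact Riemann surface of genus at least one, and $X$ is the bundle of lines in a holomorphic vector bundle $E$ of rank $r=m+1\ge2$. Thus $\dim_\C X=r$. A Hermitian metric $h$ on $E$ induces a metric on $K_{X/\Sigma}^{-1}$, whose curvature form $\omega_h$ is a Fubini--Study metric on each fiber. If $b$ is a K\"ahler form of area one on $\Sigma$, then $\omega_h+k\pi^*b$ is K\"ahler for large real $k$. We denote its class by $\Omega_k$. We write $\Gr(E)$ for the direct sum of the stable quotients in a Jordan--H\"older refinement of the Harder--Narasimhan filtration of $E$.

The flow decreases the Calabi energy $\Ca(\omega)=\int_X(S-\bar S)^2\omega^r$, whose critical points are the extremal metrics. Donaldson \cite{D04} proposed a conjectural picture of its long-time behavior. The flow should converge to a constant scalar curvature K\"ahler (cscK) metric if there is one. Otherwise it should converge modulo diffeomorphisms to an extremal metric, possibly for a different complex structure, or else degenerate. The model is the Yang--Mills flow over $\Sigma$, which takes $E$ to $\Gr(E)$ \cite{AB,Da,Ra}. On Riemann surfaces the Calabi flow always converges \cite{Chr,C01,Str}. In higher dimensions even long-time existence can fail: a finite-time singularity on $\C\PP^{10}$ is constructed in the recent preprint \cite{OAI}. It is therefore a real question for which initial metrics the picture is correct.

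The positive results for the smooth flow in higher dimensions are mainly of three kinds. The first assumes symmetry. On ruled manifolds this includes the work of Guan \cite{Gu} and Sz\'ekelyhidi \cite{Sz} on momentum-constructed metrics, and of Huang \cite{Hu} on $\PP(\mathcal O\oplus L_1\oplus L_2)$. The second starts close to a cscK or extremal metric \cite{CH,TW,HZ}. In particular, Chen--Sun \cite{CS} allow the complex structure to jump near a cscK metric; see also \cite{Lam}. The third assumes long-time existence or curvature bounds \cite{He,LWZ}. Weak solutions always exist \cite{St}, but they do not give a smooth limit. For the elliptic problem in the classes $\Omega_k$, see \cite{Ho,ACGT,Br}.

Our goal is to establish Donaldson's picture on $\PP(E)$ for every $E$, with no symmetry or smallness assumption on $h$ and $b$.

\begin{thm}\label{main}
Given $E$, $h$ and $b$ as above, there is $k_0$ such that for $k\ge k_0$ the Calabi flow $\omega(t)$ with $\omega(0)=\omega_h+k\pi^*b$ has the following properties.
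\begin{enumerate}
\item It exists for all $t\ge0$. For every $j$, the $j$-th covariant derivative of its curvature is bounded on $X\times[1,\infty)$, independently of $k$.
\item There are an extremal metric $\omega_\infty\in\Omega_k$ on $\PP(\Gr(E))$ and diffeomorphisms $\Theta_t:\PP(\Gr(E))\to X$ such that, as $t\to\infty$, $\Theta_t^*\omega(t)\to\omega_\infty$ and the pulled-back complex structures converge to that of $\PP(\Gr(E))$, both in $C^\infty$.
\item $\Ca(\omega_\infty)$ is the infimum of the Calabi energy over the class $\Omega_k$ on $X$.
\end{enumerate}
\end{thm}

The same conclusions hold on an explicit open set of initial metrics (Theorem \ref{general}). We do not treat all initial metrics in $\Omega_k$, nor small $k$. Some restriction on the class is needed, since the flows in \cite{Sz} degenerate at infinite time for certain polarizations. All three smooth alternatives in Donaldson's picture occur, and $E$ decides among them.

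\begin{cor}\label{alternatives}
The limit $\omega_\infty$ is cscK if and only if $E$ is semistable. The limit manifold is biholomorphic to $X$ if and only if $E$ is a direct sum of stable bundles.
\end{cor}

The estimates also identify the collapsed limit as $k\to\infty$. A related flow on Riemann surfaces, motivated by formal adiabatic limits, was studied by Pook \cite{Po}.

\begin{cor}\label{collapse}
Let $b(\tau)$ be the Calabi flow on $\Sigma$ with $b(0)=b$. As $k\to\infty$, the rescaled flows $(X,k^{-1}\omega(k^2\tau))$ converge to $(\Sigma,b(\tau))$ in the Gromov--Hausdorff topology, uniformly for $\tau$ in compact intervals.
\end{cor}

We work at the scale of the fibers, where $X$ looks like the cylinder $\C\times\PP^m$. This viewpoint is familiar from Hein--Tosatti's estimates for collapsing Calabi--Yau metrics \cite{HT}. Since the base is a curve, the Calabi energy at this scale is $O(1/k)$, even when $E$ is unstable. In Section \ref{cyl} we prove a quantitative rigidity theorem: near the cylinder, this energy controls the distance to the cylinder. The splitting of functions and the linearized operator used there are those of the elliptic constructions \cite{Ho,Fi,Br}. In Section \ref{flow} we show that the base cannot pinch. Parabolic smoothing then keeps the flow near the cylinder for all time, and we identify its limit.

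\section{Preliminary}

We write $\Delta_\omega=\tr_\omega\ddb$. We begin with two general results on compact K\"ahler manifolds.

\begin{thm}[\cite{CH}]\label{extend}
The Calabi flow has a unique short-time solution for smooth initial data, and it extends as long as the Ricci curvature stays bounded.
\end{thm}

\begin{thm}[\cite{BB}]\label{unique}
Two extremal metrics in one K\"ahler class differ by a holomorphic automorphism.
\end{thm}

The next lemma is known (cf.\ \cite{He}). We recall the short proof.

\begin{lma}\label{inf}
If the Calabi flow exists for all time, then $\Ca(\omega(t))$ decreases to the infimum of $\Ca$ over the K\"ahler class.
\end{lma}
\begin{proof}
Let $c^2=\lim\Ca(\omega(t))$. Let $\mathcal K$ be the K-energy and $d$ the Mabuchi distance. For any $\omega'$ in the class, Chen's inequality \cite{C09} states that
\[
\mathcal K(\omega')-\mathcal K(\omega(t))\le d(\omega',\omega(t))\Ca(\omega')^{1/2}.
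\]
Along the flow $\frac{d}{dt}\mathcal K=-\Ca$, and the speed of the flow is $\Ca^{1/2}$. Dividing by $t$ and letting $t\to\infty$ gives $c^2\le c\,\Ca(\omega')^{1/2}$.
\end{proof}

We turn to bundles over $\Sigma$. Let $\mu_1\ge\dots\ge\mu_r$ be the Harder--Narasimhan slopes of $E$, repeated according to rank, and put
\[
\mathfrak a(E)=4\pi^2\sum_i(\mu_i-\mu(E))^2\in4\pi^2(r!)^{-2}\mathbb Z.
\]
Let $F_h^\circ$ be the trace-free part of the curvature of $h$. We call $E'$ a \emph{limit} of $E$ if its $\bar\partial$-operator is a $C^\infty$ limit of operators $\bar\partial_j$, each defining a bundle isomorphic to $E$.

\begin{thm}[\cite{AB}]\label{ab}
For each K\"ahler form $b$ of area one,
\[
\inf_h\int_\Sigma\tr(i\Lambda_bF_h^\circ)^2\,b=\mathfrak a(E).
\]
If $E'$ is a limit of $E$, then $\mathfrak a(E')\ge\mathfrak a(E)$, with equality only if $E$ and $E'$ have the same slopes $\mu_i$.
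\end{thm}

The following argument is standard in the theory of the Yang--Mills flow (cf.\ \cite{Da}).

\begin{lma}\label{graded}
Suppose that a limit $E'$ of $E$ is a direct sum of stable bundles and that $\mathfrak a(E')\le\mathfrak a(E)$. Then $E'\cong\Gr(E)$.
\end{lma}
\begin{proof}
By Theorem \ref{ab}, the two bundles have the same slopes. Take a stable subbundle $G\subset E$ of slope $\mu_1$, with embeddings $\iota_j$ that are holomorphic for $\bar\partial_j$ and have $L^2$ norm one. By elliptic estimates, a subsequence converges smoothly to a nonzero holomorphic map $\iota:G\to E'$.

Since $G$ is stable and no subsheaf of $E'$ has slope greater than $\mu_1$, the map $\iota$ is injective with saturated image. The image lies in the polystable summand of $E'$ of slope $\mu_1$, so it is a direct summand. Hence $E'/\iota G$ is a direct sum of stable bundles. It is a limit of $E/G$ with the same slopes, and we conclude by induction on the rank.
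\end{proof}

Finally we need a compactness statement on the base. Let $b_0$ be the metric of area one and constant curvature $\kappa_0\le0$, with Laplacian $\Delta_0$. For $b=e^ub_0=b_0+\ddb\phi$, the curvature is $\kappa_b=e^{-u}(\kappa_0-\Delta_0u)$. The K-energy and its variation are
\begin{equation}\label{kenergy}
M(b)=\int_\Sigma u\,b+\frac{|\kappa_0|}2\int_\Sigma i\partial\phi\wedge\bar\partial\phi,\qquad
\dot M=-\int_\Sigma\dot\phi\,(\kappa_b-\kappa_0)\,b.
\end{equation}

\begin{lma}\label{base}
\begin{enumerate}
\item If $M(b)\le A$ and $\int\kappa_b^2\,b\le A$, then $\|u\|_{W^{2,2}}\le C(A,\Sigma)$.
\item There are $c_0,M_0>0$, depending only on $\Sigma$, such that $M(b)\le M_0$ whenever $\|\kappa_b-\kappa_0\|_{L^2(b)}\le c_0$.
\end{enumerate}
\end{lma}
\begin{proof}
We use the argument of Brezis--Merle \cite{BM}. Suppose that $-\Delta_0u=\gamma_1+\gamma_2$, where $\|\gamma_1\|_{L^1}\le c_1$ and $\|\gamma_2\|_{L^2}\le C$. The Green's function has a logarithmic singularity. So if $c_1=c_1(\Sigma)$ is small, Jensen's inequality bounds $\int e^{3|u-\bar u|}b_0$, where $\bar u$ is the mean of $u$. As $\int e^ub_0=1$, the mean is bounded too. Then $\kappa_be^u=(\kappa_be^{u/2})e^{u/2}$ is bounded in $L^{3/2}$. Hence $u$ is bounded in $L^\infty$, and then in $W^{2,2}$.

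For (1), take $\gamma_1=\kappa_be^u1_{\{u>T\}}$. We have $\int_{\{u>T\}}b\le(A+1)/T$, so $\|\gamma_1\|_{L^1}\le c_1$ for large $T=T(A,\Sigma)$. Also $\|\gamma_2\|_{L^2}\le e^{T/2}A^{1/2}+|\kappa_0|$.

For (2), write
\[
-\Delta_0u+|\kappa_0|(e^u-1)=(\kappa_b-\kappa_0)e^u.
\]
The right side has $L^1$ norm at most $c_0$. Multiplying by the sign of $u$ and integrating gives $|\kappa_0|\,\|e^u-1\|_{L^1}\le c_0$. Thus $\|\Delta_0u\|_{L^1}\le2c_0$. With $c_0=c_1/2$ we obtain a bound for $u$ in $L^\infty$, and hence for $M(b)$.
\end{proof}

\section{Estimates near the cylinder}\label{cyl}

In this section we associate to each K\"ahler metric $\omega\in\Omega_k$ three functions $\kappa,f,\psi$ that measure how far it is from a product. We then estimate them by the scalar curvature. Write $X_x=\pi^{-1}(x)$ and $V=\int_{X_x}\omega^m$, which depends only on $m$.

Define a K\"ahler form of area $k$ on $\Sigma$ by
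\[
\beta=(rV)^{-1}\pi_*(\omega^r),
\]
and let $\kappa=S(\beta)$. Fix a Hermitian metric on $\det E$. On each $E_x$ there is a unique Hermitian metric $h$ with this determinant such that
\begin{equation}\label{balanced}
\int_{X_x}\theta\,\omega^m=0\quad\text{for every first eigenfunction $\theta$ of }(X_x,\omega_h).
\end{equation}
This is the center of mass of Bourguignon--Li--Yau \cite{BLY}. It is the nondegenerate minimum of the proper convex function $h\mapsto\int_{X_x}\log(|v|_h^2/|v|_{h_0}^2)\,\omega^m$, where $h_0$ is any reference metric. It therefore depends smoothly on $x$ and $\omega$.

The Chern connection of $h$ splits $TX$ into vertical and horizontal parts. In this splitting
\[
\omega_h=\omega_V+f\,\pi^*\beta,\qquad
f([v])=-r\,\frac{\langle i\Lambda_\beta F_h^\circ v,v\rangle}{|v|^2},
\]
where $\omega_V$ is the fiberwise Fubini--Study metric with $\operatorname{Ric}(\omega_V)=\omega_V$. On each fiber $f$ is a first eigenfunction, and
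\begin{equation}\label{fnorm}
\frac1V\int_{X_x}f^2\omega_V^m=\frac r{r+1}\tr(i\Lambda_\beta F_h^\circ)^2.
\end{equation}

By the $\partial\bar\partial$-lemma,
\[
\omega=\omega_h+\pi^*\beta+\ddb\psi
\]
for some function $\psi$. The $r$-th powers of $\omega$ and of $\omega_h+\pi^*\beta$ have the same push-forward, because $f$ has fiberwise mean zero. So the left side of the next equation is a harmonic function of $x$, and we fix the additive constant in $\psi$ by
\begin{equation}\label{normal}
\sum_{j=0}^m\int_{X_x}\psi\,\omega^j\wedge\omega_V^{m-j}=0\quad\text{for all }x\in\Sigma.
\end{equation}
For $\omega=\omega_h+k\pi^*b$, this construction returns the conformal class of $h$, together with $\beta=kb$ and $\psi=0$.

Let $\nabla$ be the vertical covariant derivative of $\omega_V$. Let $D$ be the horizontal covariant derivative given by the Chern connection and the Levi-Civita connection of $\beta$. Parallel transport is a holomorphic isometry between fibers, so $D$ commutes with $\nabla$. Put $|v|_j=\sum_{a+c\le j}|D^a\nabla^cv|$, and let $\|v\|_j$ be the $L^2$ norm of $|v|_j$ for the measure $V^{-1}\omega_V^m\wedge\pi^*\beta$. Define
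\begin{gather*}
N_j(\omega)=\sup_X\big(|\kappa|_j+|f|_j+|\psi|_j\big),\\
W(\omega)=\frac1{rV}\int_X(S-m)^2\omega^r,\qquad
\sigma(x)=\frac1V\int_{X_x}S\,\omega^m.
\end{gather*}
The difference $W-\Ca/(rV)$ depends only on the class. The main result of this section is the following. The order $12$ is chosen generously.

\begin{thm}\label{coercive}
There are $\delta_0,C>0$, depending only on $m$, such that if $N=N_{12}(\omega)\le\delta_0$, then
\begin{align}
\|\kappa\|_0+\|f\|_2+\|\psi\|_4&\le CW^{1/2},\label{c1}\\
\|\sigma-m-\kappa\|_0&\le CNW^{1/2},\label{c2}\\
\|\kappa\|_0^2+4\|f\|_0^2&\le(1+CN)W.\label{c3}
\end{align}
\end{thm}

In particular, a metric with $N\le\delta_0$ and $S\equiv m$ is locally the product $\C\times\PP^m$. We prepare the proof with two lemmas.

Let $\Delta_V$ and $\Delta_H$ be the vertical and horizontal Laplacians, each equal to half the trace of $\nabla^2$ or $D^2$. They are self-adjoint and commute. Put
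\[
\tilde\Delta=\Delta_V+\Delta_H,\qquad L=\tilde\Delta^2+\Delta_V.
\]
The eigenvalues of $-\Delta_V$ are $j(j+m)/(m+1)$ for $j\ge0$. They are $0$, $1$, and numbers greater than $2$. Accordingly $C^\infty(X)=\V_0\oplus\V_1\oplus\V_\perp$, and this orthogonal splitting is preserved by $\Delta_H$. We have $\kappa\in\V_0$ and $f\in\V_1$. Let $\Pi$ be the projection onto $\V_0\oplus\V_1$.

\begin{lma}\label{expansion}
If $N$ is small, then
\begin{equation}\label{S}
S-m=\kappa+(2-\Delta_H)f-L\psi+Q(\kappa,f,\psi),\qquad\Pi\psi=B(\psi).
\end{equation}
The operators $Q$ and $B$ have these properties.
\begin{enumerate}
\item Their values on a fiber depend only on the horizontal jets of their arguments along that fiber, equivariantly under unitary transformations of $E_x$. Also $Q(0,0,0)=0$ and $B(0)=0$.
\item Let $(\kappa',f',\psi')$ be another triple with $f'\in\V_1$ and with derivatives up to order $12$ bounded by $CN$. Then
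\begin{align*}
\|Q(\kappa,f,\psi)-Q(\kappa',f',\psi')\|_0&\le CN\big(\|\kappa-\kappa'\|_0+\|f-f'\|_2+\|\psi-\psi'\|_4\big),\\
\|B(\psi)-B(\psi')\|_4&\le CN\|\psi-\psi'\|_4.
\end{align*}
\end{enumerate}
\end{lma}
\begin{proof}
Let $e$ be the horizontal lift of a holomorphic coordinate field on $\Sigma$, and let $\bar Z$ be vertical of type $(0,1)$. Then $[e,\bar Z]$ is again vertical of type $(0,1)$. The bracket $[e,\bar e]$ is a multiple of the fiberwise Hamiltonian field of $f$. It follows that, for any function $v$, the vertical, mixed and horizontal parts of $\ddb v$ are given by
\[
i\partial_V\bar\partial_Vv,\qquad
\partial\bar\partial v(e,\bar Z)=\bar Z(ev),\qquad
\Big(\Delta_Hv+\tfrac12\langle\nabla f,\nabla v\rangle\Big)\pi^*\beta.
\]
The volume form $\omega_h^m\wedge\pi^*\beta$ has Ricci form $\omega_h+\kappa\pi^*\beta$. Hence
\[
S=\tr_\omega(\omega_V+(f+\kappa)\pi^*\beta)-\Delta_\omega G,\qquad
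G=\log\frac{\omega^r}{r\,\omega_V^m\wedge\pi^*\beta}.
\]
So $S$ is a universal, unitarily invariant smooth function of the following quantities:
\[
\kappa,\qquad D^a\nabla^cf\quad(a\le2,\ a+c\le3),\qquad D^a\nabla^c\psi\quad(a+c\le4).
\]
To first order, the trace equals $m+f+\kappa-\Delta_V\psi$, and $G$ equals $f+\tilde\Delta\psi$. Since $\Delta_Vf=-f$, this gives the first equation in \eqref{S}, with $Q$ vanishing to second order. Vertical derivatives of elements of $\V_1$ are controlled by their fiberwise $L^2$ norms. The estimate for $Q$ now follows from the mean value theorem.

Expanding \eqref{balanced}, and using $\Delta_V\theta=-\theta$, gives
\[
\int_{X_x}\theta\psi\,\omega_V^m=\sum_{j=2}^m\binom mj\int_{X_x}\theta\,(\ddb\psi)^j\wedge\omega_V^{m-j}.
\]
Likewise \eqref{normal} expresses $\int_{X_x}\psi\,\omega_V^m$ as a combination of the integrals $\int_{X_x}\psi(\ddb\psi)^j\wedge\omega_V^{m-j}$ with $j\ge1$. Thus $\Pi\psi=B(\psi)$, where $B$ is a sum of equivariant fiberwise multilinear maps of degree at least two.

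Integration by parts on the fiber removes all derivatives from any one chosen argument of such a map. The map is therefore bounded by the $L^2$ norm of that argument times the $C^2$ norms of the others. Write $B(\psi)-B(\psi')$ as a sum of terms having one argument equal to $\psi-\psi'$, and apply $D^a$ with $a\le4$ by the Leibniz rule. This proves the estimate for $B$.
\end{proof}

\begin{lma}\label{linear}
If $N\le1$, then for all $v_0\in\V_0$, $v_1\in\V_1$ and $v\in C^\infty(X)$,
\[
\|v_0\|_0+\|v_1\|_2+\|v\|_4\le C(m)\big(\|v_0+(2-\Delta_H)v_1-Lv\|_0+\|\Pi v\|_4\big).
\]
\end{lma}
\begin{proof}
Since $\|L\Pi v\|_0\le C\|\Pi v\|_4$, we may assume $v\in\V_\perp$. The three terms $v_0$, $(2-\Delta_H)v_1$ and $Lv$ are then orthogonal. On $\V_1$ we have $2-\Delta_H=1-\tilde\Delta$. On a joint eigenspace of $(-\Delta_H,-\Delta_V)$ in $\V_\perp$, with eigenvalues $a\ge0$ and $\lambda>2$, the operator $L$ acts by
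\[
(a+\lambda)^2-\lambda\ge\tfrac29(1+a+\lambda)^2.
\]
It remains to use $\|w\|_{2j}\le C\|(1-\tilde\Delta)^jw\|_0$ for $j=1,2$. This follows by integrating by parts and commuting derivatives. The commutators involve only the curvature of $\PP^m$ and derivatives of $\kappa$ and $f$ that are bounded by $N$. No bound on the injectivity radius is needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coercive}]
Put $U=\|\kappa\|_0+\|f\|_2+\|\psi\|_4$. Lemma \ref{expansion} gives $\|Q\|_0+\|\Pi\psi\|_4\le CNU$. Since $|G|\le CN$, we also have $\|S-m\|_0^2\le(1+CN)W$. By Lemma \ref{linear}, $U\le CW^{1/2}+CNU$. This proves \eqref{c1} for small $\delta_0$.

Applying $\Pi$ to \eqref{S} now gives
\begin{equation}\label{proj}
\|\Pi(S-m)-\kappa-(2-\Delta_H)f\|_0\le CNW^{1/2}.
\end{equation}
On a fiber, $\omega^m=(1+O(N))\omega_V^m$. So $\sigma-m$ differs from the $\V_0$ component of $S-m$ by $O(NW^{1/2})$ in $L^2$, and \eqref{c2} follows. Finally, \eqref{c3} follows from \eqref{proj}, orthogonality, and $2-\Delta_H\ge2$.
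\end{proof}

The same linear estimate gives a rigidity statement for extremal metrics. For a fixed bundle and large $k$, the splitting below is due to \cite{ACGT}. We need a version that is uniform in the bundle.

\begin{prop}\label{split}
After decreasing $\delta_0(m)$, the following holds. If $\omega\in\Omega_k$ is extremal and $N\le\delta_0$, then $E$ is a direct sum of stable bundles. If $\omega$ is also cscK, then $E$ is polystable.
\end{prop}
\begin{proof}
The Hamiltonian field of $S$ is holomorphic and Killing, and it has a zero. Its projection to $\Sigma$ vanishes because the genus is positive. So it is induced by a trace-free holomorphic endomorphism $\xi$ of $E$. Its flow preserves $\omega$ and each fiber, and therefore preserves $h$ and $\psi$. Hence $\xi$ is skew-Hermitian, and being holomorphic it is parallel.

Let $\theta\in\V_1$ be its Hamiltonian for $\omega_V$. Then $D\theta=0$, and
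\begin{equation}\label{ham}
S=\text{const}+\theta+\tfrac12\langle\nabla\theta,\nabla\psi\rangle,\qquad|\nabla\theta|\le C|dS|\le CN.
\end{equation}
Let $E=\bigoplus E_i$ be the parallel splitting into eigenbundles of $\xi$. Let $\Av$ denote fiberwise averaging over the group $\prod U(E_{i,x})$. These groups form a parallel family, so $\Av$ commutes with $D$, $\Delta_V$ and $\Pi$. Put
\[
f_*=f-\Av f,\qquad\psi_*=\psi-\Av\psi.
\]
The functions $\kappa$ and $\theta$ are invariant under the group. By equivariance, so are $Q(\kappa,\Av f,\Av\psi)$ and $B(\Av\psi)$. Applying $1-\Av$ to \eqref{S} and \eqref{ham} gives
\begin{align*}
(2-\Delta_H)f_*-L\psi_*&=\tfrac12\langle\nabla\theta,\nabla\psi_*\rangle-(1-\Av)\big[Q(\kappa,f,\psi)-Q(\kappa,\Av f,\Av\psi)\big],\\
\Pi\psi_*&=(1-\Av)\big[B(\psi)-B(\Av\psi)\big].
\end{align*}
Lemmas \ref{expansion} and \ref{linear} yield $\|f_*\|_2+\|\psi_*\|_4\le CN(\|f_*\|_2+\|\psi_*\|_4)$. Thus $f_*=0$ for small $\delta_0$.

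This says that $\Lambda_\beta F_h^\circ$ is a scalar on each $E_i$. So each $E_i$ is projectively flat, and hence polystable. If $S$ is constant, then $\xi=0$ and there is only one summand.
\end{proof}

To apply parabolic estimates we must pass between $N_j$ and norms in coordinates. By a \emph{chart} we mean a coordinate disc $\mathbb D\subset\Sigma$, from a fixed atlas rescaled by $\sqrt k$, together with a holomorphic trivialization $\pi^{-1}(\mathbb D)\cong\mathbb D\times\PP^m$. We say that $\omega$ is \emph{$C^j$-bounded} in a chart if it is uniformly equivalent to the standard product metric and bounded in $C^j$.

\begin{lma}\label{charts}
In the following statements, all bounds and radii are independent of $k\ge1$.
\begin{enumerate}
\item Suppose $\beta=ke^ub_0$ with $|u|\le A$, and $N_{12}\le\delta_0$, and $N_j\le A$ for some $j\ge12$. Then each point of $\Sigma$ is the center of a chart of definite radius in which $\omega$ is $C^{j-2}$-bounded.
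\item If $\omega$ is $C^{j+2}$-bounded in a chart, then $\kappa,f,\psi$ are bounded in $C^j$ there. Moreover their covariant and coordinate norms up to order $j$ are comparable.
\end{enumerate}
\end{lma}
\begin{proof}
(1) Interior estimates for $-\Delta_{kb_0}u=\kappa e^u-\kappa_0/k$ bound $u$ in $C^{j+1}$. In a radial gauge on a small disc, the trace-free part of the connection form is small. So the $\bar\partial$-equation can be solved by a contraction argument. This gives a holomorphic frame in which $h$, normalized to have determinant one, is close to the identity. Elliptic estimates for $F_h^\circ=\bar\partial(h^{-1}\partial h)$ then bound $h$ in $C^{j+1}$. Hence $\psi$ is bounded in $C^j$, and the assertion follows.

(2) The form $\beta$ is a fiber integral, so it is bounded in $C^{j+2}$. The fiber measures have densities bounded above and below, so their centers of mass stay in a compact set. Differentiating \eqref{balanced} bounds the normalized $h$ in $C^{j+2}$. This bounds $\kappa$, $f$ and the connection coefficients. Finally, $\psi$ is determined by the fiberwise equation $\Delta_V\psi=\tr_{\omega_V}(\omega|_{X_x})-m$ and by \eqref{normal}, so it is bounded in $C^j$.
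\end{proof}

\section{Long-time estimates of the Calabi flow}\label{flow}

We now prove the following more general form of Theorem \ref{main}.

\begin{thm}\label{general}
Given $E$ and $\Lambda>0$, there is $k_0$ with the following property. If $k\ge k_0$ and $\omega(0)\in\Omega_k$ satisfies
\begin{equation}\label{data}
N_{20}(\omega(0))<\Lambda/k,\qquad M(\beta(0)/k)<\Lambda,
\end{equation}
then all conclusions of Theorem \ref{main} hold.
\end{thm}

The conditions \eqref{data} are open. For $\omega_h+k\pi^*b$ we have $\psi=0$, while $k\kappa$ and $kf$ are fixed functions and each horizontal derivative gains a factor $k^{-1/2}$. So \eqref{data} holds with $\Lambda=\Lambda(h,b)$, and Theorem \ref{main} follows.

From now on, constants may depend on $\Sigma,m,\Lambda$, but not on $k$ or $t$. Along the flow we write
\[
b_k(t)=\beta(t)/k=e^{u}b_0,\qquad\eta=k(\sigma-m-\kappa).
\]
Theorem \ref{general} rests on the next proposition.

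\begin{prop}\label{apriori}
Assume \eqref{data} with $k$ large. Then the flow exists for all time, and for some $\alpha>0$,
\[
kW\le C,\qquad\|u\|_{W^{2,2}}\le C,\qquad N_{12}+\|\eta\|_{L^2(b_k)}\le Ck^{-\alpha}.
\]
Moreover $N_j\le C_j$ for all $j$ and all $t\ge1$.
\end{prop}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{general}]
Part (1) is immediate from the proposition. Fix $k$ large and let $t_j\to\infty$. The metrics $\beta(t_j)$ are bounded in $C^\infty(\Sigma)$ and bounded below. The curvature of $h(t_j)$ is bounded with all its covariant derivatives, since its trace is a fixed form.

By Uhlenbeck's theorem \cite{Uh}, after unitary bundle isomorphisms and passing to a subsequence, the Chern connections converge smoothly. They define a limit $E'$ of $E$. After the induced diffeomorphisms, a further subsequence of $\psi(t_j)$ converges smoothly too. So $(X,\omega(t_j))$ converges smoothly to a K\"ahler manifold $(\PP(E'),\omega_\infty)$, with $\omega_\infty\in\Omega_k$ and $N_{12}(\omega_\infty)\le Ck^{-\alpha}$.

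The derivative $\frac d{dt}\Ca$ is a negative constant times $\int|\bar\partial\operatorname{grad}^{1,0}S|^2\omega^r$. It is integrable in $t$, and by (1) it is uniformly continuous on $[1,\infty)$. It therefore tends to zero, and $\omega_\infty$ is extremal. By Proposition \ref{split}, $E'$ is a direct sum of stable bundles. By Lemma \ref{inf}, $W(\omega_\infty)$ is the infimum of $W$ over the class $\Omega_k$ on $X$. This gives (3).

Next we compare $\mathfrak a(E')$ with $\mathfrak a(E)$. The Cauchy--Schwarz inequality gives $\|\kappa\|_0^2\ge\kappa_0^2/k$. Applying \eqref{c3}, \eqref{fnorm} and Theorem \ref{ab} on $\PP(E')$, we get
\[
kW(\omega_\infty)\ge\kappa_0^2+\frac{4r}{r+1}\mathfrak a(E')-Ck^{-\alpha}.
\]
For the upper bound, fix $\epsilon>0$ and a metric $h'$ on $E$ with
\[
\int\tr(i\Lambda_{b_0}F_{h'}^\circ)^2b_0\le\mathfrak a(E)+\epsilon.
\]
Let $f'$ be the function $f$ associated with $h'$ and $b_0$. By \eqref{S}, the metric $\omega_{h'}+k\pi^*b_0$ satisfies $k(S-m)=\kappa_0+2f'+O(1/k)$. Using it as a competitor,
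\[
kW(\omega_\infty)\le\kappa_0^2+\frac{4r}{r+1}(\mathfrak a(E)+\epsilon)+C(h')/k.
\]
The values of $\mathfrak a$ lie in $4\pi^2(r!)^{-2}\mathbb Z$. Take $\epsilon=\pi^2(r!)^{-2}$, and then $k_0$ large in terms of $E$ and $\Lambda$. We obtain $\mathfrak a(E')\le\mathfrak a(E)$, so $E'\cong\Gr(E)$ by Lemma \ref{graded}.

Thus every sequence $t_j\to\infty$ has a subsequence converging to an extremal metric in $\Omega_k$ on $\PP(\Gr(E))$. By Theorem \ref{unique}, all these limits are holomorphically isometric. Hence the whole flow converges modulo diffeomorphisms, which is (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Let $\delta\le\delta_0$ be a small constant, independent of $k$, to be chosen below. For large $k$ we have $N_{12}(\omega(0))<\delta$. Let $[0,T)$ be the largest interval on which the flow exists and $N_{12}<\delta$. Initially $|S-m|\le C/k$ by \eqref{S}, and the volume of $X$ is $rVk$. Since $W$ is nonincreasing,
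\begin{equation}\label{energy}
W(\omega(t))\le C/k.
\end{equation}

\noindent\textbf{Claim 1.} If $\delta$ is small enough, then $\|u\|_{W^{2,2}}\le C$ on $[0,T)$.

We have $\kappa_{b_k}=k\kappa$. So \eqref{c1}, \eqref{c2} and \eqref{energy} give
\begin{equation}\label{error}
\int_\Sigma\kappa_{b_k}^2\,b_k=k\|\kappa\|_0^2\le C,\qquad
\|\eta\|_{L^2(b_k)}\le CN_{12}.
\end{equation}
These constants do not depend on $\delta$. We choose $\delta$ so that $\|\eta\|_{L^2(b_k)}\le c_0$, with $c_0$ from Lemma \ref{base}.

Differentiating the definition of $\beta$ gives the exact equation
\[
\partial_t\beta=V^{-1}\pi_*(\ddb S\wedge\omega^m)=\ddb\sigma.
\]
Therefore $b_k=b_0+\ddb\phi_k$, where
\begin{equation}\label{baseflow}
k^2\partial_t\phi_k=\kappa_{b_k}-\kappa_0+\eta.
\end{equation}
Put $y=\|\kappa_{b_k}-\kappa_0\|_{L^2(b_k)}$. By \eqref{kenergy},
\[
k^2\frac d{dt}M(b_k)\le-y(y-c_0).
\]
Whenever $M(b_k)>M_0$, Lemma \ref{base}(2) gives $y>c_0$, so $M(b_k)$ is decreasing. Hence $M(b_k)\le\max(\Lambda,M_0)$ on $[0,T)$. The claim follows from \eqref{error} and Lemma \ref{base}(1).

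\medskip
\noindent\textbf{Claim 2.} For each $t_1\in[0,T)$, every point of $\Sigma$ is the center of a chart of definite radius in which $\omega(t_1)$ is $C^{15}$-bounded. If $t_1\ge1$, it is $C^j$-bounded there for every $j$.

Let $t_0=\max(0,t_1-1)$. By Claim 1 and Lemma \ref{charts}(1), there is a chart in which $\omega(t_0)$ is $C^{10}$-bounded. If $t_0=0$, we may take it to be $C^{18}$-bounded, by \eqref{data}.

The bound $N_{12}<\delta$ and \eqref{S} control the first eight $\omega(t)$-covariant derivatives of $S$. In particular they control five derivatives of $\partial_t\omega$. Integrating in time, as in \cite[Lemma 2.4]{Ha}, shows that $\omega(t)$ is $C^5$-bounded in this same chart for $t\in[t_0,t_1]$. It follows that $S$ is bounded in $C^6$ there.

On small coordinate balls, choose a potential $\varphi(t_0)$ for $\omega(t_0)$, and set $\varphi(t)=\varphi(t_0)+\int_{t_0}^tS$. Then $\omega(t)=\ddb\varphi(t)$, and both $\varphi$ and $\partial_t\varphi$ are bounded in $C^6$. The flow equation has the form
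\[
\partial_t\varphi+g^{i\bar j}g^{p\bar q}\varphi_{i\bar jp\bar q}=R(g^{-1},\partial g,\bar\partial g),\qquad g_{i\bar j}=\varphi_{i\bar j},
\]
with $R$ a polynomial. It is uniformly parabolic, with coefficients that are Lipschitz in space and time.

If $t_1-t_0=1$, we differentiate in space repeatedly and apply the interior Schauder estimates. This bounds all derivatives of $\varphi(t_1)$ on smaller balls. If $t_0=0$, we use instead the Schauder estimates that are local in space and hold up to the initial time. The initial potential is bounded in $C^{19}$, so $\varphi(t_1)$ is bounded in $C^{18}$. This proves the claim.

\medskip
\noindent\textbf{Claim 3.} We have $N_{12}\le Ck^{-\alpha}$ on $[0,T)$.

By Claim 2 and Lemma \ref{charts}(2), the functions $\kappa,f,\psi$ are bounded in $C^{13}$ in each of these charts. The charts are embedded, so \eqref{c1} and \eqref{energy} bound their $L^2$ norms there by $Ck^{-1/2}$. Interpolating between these two bounds proves the claim, with $\alpha=\alpha(m)>0$.

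\medskip
Now take $k$ so large that $Ck^{-\alpha}<\delta/2$. The curvature is bounded on $[0,T)$. If $T$ were finite, the flow would extend past $T$ by Theorem \ref{extend}, with $N_{12}<\delta$ by continuity. This contradicts the choice of $T$, so $T=\infty$. The remaining estimates follow from \eqref{error}, Claim 2 and Lemma \ref{charts}(2).
\end{proof}

We finish with the two corollaries.

\begin{proof}[Proof of Corollary \ref{alternatives}]
If $\omega_\infty$ is cscK, then $\Gr(E)$ is polystable by Proposition \ref{split}, so $E$ is semistable. Conversely, if $E$ is semistable, then $\Gr(E)$ has a projectively flat metric $h$ by the Narasimhan--Seshadri theorem. The metric $\omega_h+k\pi^*b_0$ is then cscK, and so is $\omega_\infty$ by Theorem \ref{unique}.

If $E$ is a direct sum of stable bundles, then $E\cong\Gr(E)$. Conversely, a biholomorphism $\PP(E)\to\PP(\Gr(E))$ maps fibers to fibers, because the genus is positive. So $E$ is obtained from $\Gr(E)$ by pulling back under an automorphism of $\Sigma$ and tensoring with a line bundle. It is therefore a direct sum of stable bundles.
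\end{proof}

\begin{proof}[Proof of Corollary \ref{collapse}]
Use the time variable $\tau=t/k^2$, on a fixed compact interval. Write $b(\tau)=e^{v}b_0=b_0+\ddb\phi$ with $\partial_\tau\phi=\kappa_{b(\tau)}-\kappa_0$. Put $w=\phi_k-\phi$, normalized so that $w(0)=0$. Then $\Delta_0w=e^u-e^v$, and \eqref{baseflow} becomes
\[
e^v\partial_\tau w=-\Delta_0(u-v)-\kappa_{b_k}\Delta_0w+e^v\eta.
\]
Multiply by $w$ and integrate against $b_0$. As $u$ and $v$ are bounded, $(u-v)\Delta_0w\ge c(\Delta_0w)^2$. Also $\kappa_{b_k}$ is bounded in $L^2$, and $\|w\|_{L^\infty}\le\epsilon\|\Delta_0w\|_{L^2}+C_\epsilon\|w\|_{L^2}$ for every $\epsilon>0$. We obtain
\[
\frac d{d\tau}\int_\Sigma w^2e^vb_0\le C\int_\Sigma w^2e^vb_0+Ck^{-2\alpha}.
\]
Thus $w\to0$ in $L^2$ as $k\to\infty$. Since $u$ is bounded in $W^{2,2}$, it follows that $u\to v$ uniformly.

Finally, $k^{-1}\omega=(1+O(k^{-\alpha}))(k^{-1}\omega_V+\pi^*b_k)$ as quadratic forms. The last metric makes $\pi$ a Riemannian submersion onto $(\Sigma,b_k)$ with fibers of diameter $O(k^{-1/2})$. This gives the Gromov--Hausdorff convergence.
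\end{proof}

\end{document}
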